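\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\KK}{\mathbb K}
\newcommand{\A}{\mathfrak a}\newcommand{\B}{\mathfrak b}
\newcommand{\C}{\mathfrak c}\newcommand{\D}{\mathfrak d}
\newcommand{\T}{\mathfrak t}\newcommand{\SG}{\mathfrak S}
\newcommand{\grt}{\mathfrak{grt}_1}
\newcommand{\cU}{\mathcal U}\newcommand{\cM}{\mathcal M}
\newcommand{\LBA}{\mathrm{LBA}}\newcommand{\Ger}{\mathrm{Ger}}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\Har}{\mathrm{Har}}
\newcommand{\Ar}{\mathrm{Ar}}\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\pa}{\partial}

\begin{document}

\title{On the universal cohomology of Lie bialgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

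\begin{abstract}
Enriquez (math/0101059) determined the universal endomorphisms of the adjoint representation of a Lie bialgebra $\A$, and the universal derivations of $\A$. These are two of the universal cohomology groups $H^p(\A,\Hom(\A^{\otimes n},\A^{\otimes m}))$. We identify all these groups with the cohomology of complexes of graphs, hence with weight zero cohomology of moduli spaces of curves. For $p=0$, we show that every functorial invariant operation, universal or not, is built from the bracket alone. We also prove that the universal invariants in tensor powers of the enveloping algebra of the double are the horizontal chord diagrams, and that the higher cohomology with these coefficients vanishes. Finally, we deduce that the Etingof--Kazhdan construction is a bijection from associators to equivalence classes of quantization functors.
\end{abstract}

\maketitle

\section{Main results}

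\subsection{Results on invariant operations}

Throughout, $\KK$ is a field of characteristic zero and $\A$ is a Lie bialgebra over $\KK$, with bracket $\mu$, cobracket $\delta$, dual $\B$ and double $\D$. A map $\A^{\otimes n}\to\A^{\otimes m}$ is \emph{universal} if it is given by an element of the prop $\LBA$ of Lie bialgebras, that is, by a fixed linear combination of compositions of $\mu$, $\delta$ and permutations. Universal maps are graded by their \emph{weight}, the number of cobrackets. We write $F(V)$ and $T(V)$ for the free Lie algebra and the tensor algebra of $V$.

The main theorem of \cite{E2} states that the group $\mathcal G_0(\KK)$ of universal automorphisms of the adjoint representation is $1+\hbar\KK[[\hbar]]$. It amounts to saying that a universal $\A$-module map $\A\to\A$ is a scalar. We extend this to all tensor powers, and remove the hypothesis of universality.

\begin{thm}\label{thm:inv}
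Let $n\geq0$, $m\geq1$, and let $f_\A:\A^{\otimes n}\to\A^{\otimes m}$ be $\A$-module maps depending functorially on the Lie bialgebra $\A$. Then there is a unique $P\in F(e_1,\ldots,e_n)^{\otimes m}$, of degree one in each $e_i$, such that $f_\A(x_1\otimes\cdots\otimes x_n)=P(x_1,\ldots,x_n)$ for all $\A$ and all $x_1,\ldots,x_n\in\A$.
\end{thm}

Conversely, every such $P$ defines functorial module maps.

\subsection{Universal cohomology with tensor coefficients}

Let $C^p(n,m)$ be the space of universal maps $\wedge^p\A\otimes\A^{\otimes n}\to\A^{\otimes m}$. The Chevalley--Eilenberg differential $d$ of the $\A$-module $\Hom(\A^{\otimes n},\A^{\otimes m})$ makes $C(n,m)$ a complex. Let $H^p(n,m)$ be its cohomology. Theorems 1.1 and 1.2 of \cite{E2} read
\begin{equation}\label{eq:enr}
H^0(1,1)=\KK\,\id,\qquad H^1(0,1)=\KK\,\mu\delta .
\end{equation}

Consider finite graphs with $n$ labelled univalent vertices called inputs, $m$ labelled univalent vertices called outputs, and $v$ unlabelled \emph{black} vertices of valence $\geq3$. Loops and multiple edges are allowed, and each connected component must contain an output. Let $G(n,m)$ be spanned by such graphs with an ordering of their $e$ edges, a change of ordering acting by its sign. The degree of a graph is $m+2v-e$ and its weight is $e-v-n$. The differential is the sum of all ways of splitting a black vertex into two black vertices joined by a new edge, which is placed first.

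\begin{thm}\label{thm:graphs}
For all $n\geq0$, $m\geq1$ and $p$, there is an isomorphism $H^p(n,m)\simeq H^p(G(n,m))$. It preserves weights, and it is $\SG_n\times\SG_m$-equivariant if the action of $\SG_m$ on graphs is twisted by the sign.
\end{thm}

Let $H_{\rm conn}(n,m)$ be the part corresponding to connected graphs. Then $H(n,m)$ is the direct sum, over the partitions of the set of inputs and outputs into blocks each containing an output, of the tensor products of the spaces $H_{\rm conn}$ of the blocks. Let $W_0H_c(\cM_{g,r})$ be the weight zero part of the compactly supported cohomology, with coefficients in $\KK$, of the moduli space of curves of genus $g$ with $r$ marked points.

\begin{cor}\label{cor:moduli}
If $2g+n+m\geq3$ and $(g,n+m)\neq(1,1)$, the part of weight $g+m-1$ of $H^p_{\rm conn}(n,m)$ is isomorphic to
$$W_0H_c^{\,p+2g+n-2}(\cM_{g,n+m}).$$
The remaining parts of the spaces $H_{\rm conn}$ are spanned by the three classes $\id$, $\delta$ and $\mu\delta$. Moreover, $H^1(0,2)=\KK\delta$.
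\end{cor}

The connected part of $C(n,m)$ is Merkulov's twisted properad of Lie bialgebras. He proved in \cite{Me} that its cohomology contains that of the graph complexes with labelled hairs, and Theorem \ref{thm:graphs} identifies all of it. The case $n=0$ is also close to the comparison of oriented and unoriented hairy graphs in \cite{AWZ}. The link between graphs and $\cM_{g,r}$ is due to Chan, Galatius and Payne \cite{CGP}. We do not compute the groups $W_0H_c(\cM_{g,r})$, which are unknown in general.

\subsection{Invariants of the universal algebras}

Let $r=\sum_i a_i\otimes b_i\in\A\otimes\B$ be the canonical element. Let $\cU_n^p$ be the space of universal elements of $\wedge^p\B\otimes U(\D)^{\otimes n}$. These are the expressions in copies of $r$ in which the $a$'s stand to the left of the $b$'s in each factor $U(\D)$; see (\ref{eq:U}) below. The space $\cU_n^0$ is the universal algebra of \cite{E1,E3}. It is also the algebra of universal endomorphisms of a tensor product of $n$ Drinfeld--Yetter modules \cite{ATL2}. The diagonal adjoint action of $\A$ makes $\cU_n=\bigoplus_p\cU_n^p$ a complex.

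Let $\T_n$ be the Lie algebra with generators $t_{ij}=t_{ji}$ $(1\leq i\neq j\leq n)$ of weight one, and relations $[t_{ij},t_{kl}]=[t_{ij},t_{ik}+t_{jk}]=0$ for distinct indices. Enriquez proved that $t_{ij}\mapsto r^{i,j}+r^{j,i}$ defines an injection of $U(\T_n)$ into $\cU^0_n$ \cite[\S1.13]{E3}. Its image consists of invariants.

\begin{thm}\label{thm:chords}
For all $n\geq1$, we have $H^0(\cU_n)=U(\T_n)$, and $H^p(\cU_n)=0$ for $p>0$.
\end{thm}

This gives the group which comes after the two in (\ref{eq:enr}). Recall from \cite[\S5]{Dr2} that the graded Grothendieck--Teichm\"uller Lie algebra $\grt$ is the space of $\psi\in\T_3$ such that
\begin{equation}\label{eq:grt}
\begin{gathered}
\psi^{3,2,1}=-\psi,\qquad \psi+\psi^{2,3,1}+\psi^{3,1,2}=0,\\
\psi^{2,3,4}-\psi^{12,3,4}+\psi^{1,23,4}-\psi^{1,2,34}+\psi^{1,2,3}=0 .
\end{gathered}
\end{equation}

\begin{cor}\label{cor:grt}
There is a weight-preserving linear isomorphism $\iota:\grt\to H^2(0,1)$.
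\end{cor}

The Deligne--Drinfeld conjecture has recently been proved \cite{OAI,W2}. So $H^2(0,1)$ has the graded dimension of a free Lie algebra with one generator in each weight $3,5,7,\ldots$. We will not use this fact.

\subsection{Results on quantization functors}

Identify $U(\A)$ with $S(\A)$ by symmetrization. A \emph{quantization functor} $Q$ is a bialgebra structure $(\sum\hbar^km_k,\sum\hbar^k\Delta_k)$ on $U(\A)[[\hbar]]$, with the usual unit and counit, such that

1) $(m_0,\Delta_0)$ is the usual structure, and $\Delta_1-\Delta_1^{\rm op}=\delta$ on $\A$;

2) the components of $m_k$ and $\Delta_k$ are universal maps of weight $k$.

\noindent Two functors are \emph{equivalent} if they are conjugate by a map $G=\id+\sum_{k\geq1}\hbar^kg_k$, where the components of $g_k$ are universal of weight $k$. This is the notion used in \cite{E3}, with $\hbar$ recording the weight.

In \cite{E2}, the computation of $\mathcal G_0(\KK)$ serves to parametrize the quantization functors compatible with duals and doubles by a scalar and an element of an auxiliary set, which is left undetermined. Our normalization of weights fixes the scalar. We impose no compatibility condition, and we use associators instead of the auxiliary set. An associator is a group-like series $\Phi(t_{12},t_{23})$ over $\KK$ satisfying the pentagon and hexagon equations with $R=e^{t_{12}/2}$. Etingof and Kazhdan \cite{EK1,EK2} attach a quantization functor $Q_\Phi$ to each associator.

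\begin{thm}\label{thm:EK}
Every quantization functor is equivalent to $Q_\Phi$ for exactly one associator $\Phi$.
\end{thm}

The closest earlier result is due to Merkulov and Willwacher \cite{MW}. Using graph complexes, they showed that homotopy classes of universal quantizations form a torsor under the Grothendieck--Teichm\"uller group, and can therefore be identified with associators. Theorem \ref{thm:EK} shows that the map $\Phi\mapsto Q_\Phi$ itself is a bijection. Its proof does not use \cite{MW}.

\section{Proof of Theorem \ref{thm:inv}}

Recall that $T(W)=U(F(W))$. An element of a $T(W)$-module is called \emph{torsion} if a nonzero element of $T(W)$ kills it.

\begin{lemma}\label{lem:tors}
If $w_1,\ldots,w_n$ is a basis of $W$, with $n\geq1$, then $w_1\otimes\cdots\otimes w_n$ is a torsion element of $F(W)^{\otimes n}$.
\end{lemma}

\begin{proof}
The part of degree $k$ of $F(W)$ has dimension at most $n^k/k$. So that of $F(W)^{\otimes n}$ has dimension at most
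$$n^k\sum_{k_1+\cdots+k_n=k}\frac1{k_1\cdots k_n}\leq n^k\,\frac{n^2(1+\log k)^{n-1}}{k}=o(n^k),$$
because one of the $k_i$ is at least $k/n$. The part of degree $k$ of $T(W)$ has dimension $n^k$. Acting on our element, it maps to the part of degree $k+n$ of $F(W)^{\otimes n}$, and this map has a kernel for large $k$.
\end{proof}

\begin{lemma}\label{lem:free}
If $W\subset V$, every torsion element of the $T(W)$-module $F(V)^{\otimes m}$ lies in $F(W)^{\otimes m}$.
\end{lemma}

\begin{proof}
Write $V=W\oplus W'$. Under the adjoint action of $W$, we have $T(V)=T(W)\oplus R$, with $R=T(W)\otimes W'T(V)$. The module $R$ is the tensor product of the left regular module with another module. Over a Hopf algebra, the tensor product of a free module with any module is free. So $R$ is free, and $T(V)^{\otimes m}$ is the direct sum of $T(W)^{\otimes m}$ and a free module. As $T(W)$ has no zero divisors, all torsion elements lie in $T(W)^{\otimes m}$. Finally, $T(W)^{\otimes m}\cap F(V)^{\otimes m}=F(W)^{\otimes m}$.
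\end{proof}

\begin{proof}[End of proof of Theorem \ref{thm:inv}]
If $n=0$, functoriality for the morphism $0\to\A$ gives $f=0$. Let $n\geq1$. As in \cite{E2}, we use the fact that the cobracket of a Lie coalgebra $\C$ extends uniquely to a Lie bialgebra structure on $F(\C)$.

Let $E$ be the space with basis $e_1,\ldots,e_n$ and zero cobracket, and set $P=f_{F(E)}(e_1\otimes\cdots\otimes e_n)$. Given $x_1,\ldots,x_n\in\A$, let $\C=\A\oplus E$. The two projections extend to Lie bialgebra morphisms $\alpha:F(\C)\to\A$ and $\beta:F(\C)\to F(E)$.

The elements $w_i=x_i+e_i$ are linearly independent. Since $f_{F(\C)}$ is a module map, Lemmas \ref{lem:tors} and \ref{lem:free} give
$$f_{F(\C)}(w_1\otimes\cdots\otimes w_n)=P'(w_1,\ldots,w_n)$$
for some $P'\in F(E)^{\otimes m}$. Applying $\beta$, we find $P'=P$. Applying $\alpha$, we find $f_\A(x_1\otimes\cdots\otimes x_n)=P(x_1,\ldots,x_n)$. Taking $\A=F(E)$ and $x_i=\lambda_ie_i$, with $\lambda_i\in\KK$, shows that $P$ has degree one in each $e_i$ and is unique.
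\end{proof}

\section{Proofs of Theorem \ref{thm:graphs} and Corollary \ref{cor:moduli}}

We first recognize $C(n,m)$ as a Harrison complex built from the Gerstenhaber operad. We then replace this operad by Kontsevich's graphs. The second step follows a method from the study of spaces of long knots; see \cite{LT,AT,W1}.

\subsection{Harrison complexes}

We use the following standard fact.

\begin{lemma}\label{lem:coH}
Equip the tensor algebra of $S(V)[-1]$ with the co-Hochschild differential, given on generators by $\pa c=1\otimes c-\Delta_0c+c\otimes1$. Its cohomology is $\wedge V$. The free graded Lie algebra on $S(V)[-1]$ is a subcomplex, whose cohomology is $V$, placed in degree $1$.
\end{lemma}

The first statement is \cite[Prop.~2.2]{Dr1}. The second follows from it, because symmetrization identifies the whole complex with the symmetric algebra of the subcomplex.

Let $\Ger(I)$ be the multilinear part of the free unital Gerstenhaber algebra on generators $y_i$, $i\in I$, of degree $0$. The bracket has degree $-1$. For a new index $0$, there are operations $\Ger(I)\to\Ger(I\sqcup\{0\})$ given by
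$$\gamma\mapsto y_0\gamma\qquad\text{and}\qquad\gamma\mapsto\gamma|_{y_s\to y_0y_s}\quad(s\in I).$$
With relabellings, they make $\Ger$ a contravariant functor on the category of finite sets and partially defined surjections. We call any such functor $M$, with values in complexes, a \emph{module}, and we use the same notation for its operations.

Let $\Har_m(M)$ be the sum over $N$ of the $\SG_N$-coinvariants of the tensor product of $M(N)$ with the multilinear part of $F(x_1,\ldots,x_N)^{\otimes m}$. Here the $x_s$ are odd, of degree $1$. The differential is
\begin{equation}\label{eq:har}
d(\gamma\otimes P)=d_M\gamma\otimes P+(-1)^{|\gamma|}\Big(y_0\gamma\otimes[x_0,P]-\frac12\sum_s\gamma|_{y_s\to y_0y_s}\otimes\xi_sP\Big),
\end{equation}
where $\xi_s$ is the odd derivation sending $x_s$ to $[x_0,x_s]$ and the other variables to $0$.

If we allow associative words in the $x_s$, formula (\ref{eq:har}) defines the usual complex of $M$ with $m$ commuting families of cofaces. For $m=1$ this is $\bigoplus_NM(N)$, and the alternating sum of the cofaces is
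\begin{equation}\label{eq:cosimp}
\pa\gamma=\gamma^{2,\ldots,N+1}-\gamma^{12,3,\ldots,N+1}+\cdots+(-1)^{N+1}\gamma^{1,\ldots,N}.
\end{equation}
By the PBW theorem, $\Har_m(M)$ is a direct summand of this larger complex.

\subsection{Description of $C(n,m)$}

Let $L_x,T_x$ be the free Lie and associative algebras on even variables $x_1,\ldots,x_N$, and define $L_y,T_y$ in the same way. The subscript $[N]$ will mean that we take the part which is multilinear in the $x$'s and in the $y$'s, modulo simultaneous permutations. By \cite[\S2.1]{E2} and \cite[\S1.2]{E3},
\begin{equation}\label{eq:LBA}
\LBA(n,m)=\bigoplus_N\big(L_y^{\otimes n}\otimes L_x^{\otimes m}\big)_{[N]} .
\end{equation}
An element is evaluated in $\B^{\otimes n}\otimes\A^{\otimes m}$ by substituting a copy of $r$ for each pair $(x_s,y_s)$. Its weight is $N-n$.

We compute with dual bases, as if $\A$ were finite-dimensional. This is legitimate: universal maps are separated by the Lie bialgebras $F(\C)$ with $\C$ dual to a free nilpotent Lie algebra of finite rank, and these are graded with finite-dimensional components.

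Let $Z=\{z_1,\ldots,z_n\}$ be a set of further generators. Let $D_n(I)\subset\Ger(I\sqcup Z)$ be the span of the products
$$\omega_0\,[\omega_1,z_1]\cdots[\omega_n,z_n],$$
where the $\omega_k$ involve only the $y_i$. Then $D_n$ is a module. By the Leibniz rule we may take $\omega_1,\ldots,\omega_n$ to be Lie words. Thus, up to degree shifts, $D_n(I)$ is the multilinear part of $S(L_y)\otimes L_y^{\otimes n}$. The weight of a product is its number of brackets minus $n$.

\begin{lemma}\label{lem:C}
The complexes $C(n,m)$ and $\Har_m(D_n)$ are isomorphic.
\end{lemma}

\begin{proof}
Equip $A=\wedge\B$ with the Schouten bracket of $\B$ and the Chevalley--Eilenberg differential $d_A$ of $\A$. The cocycle condition on $\delta$ says that $A$ is a differential Gerstenhaber algebra. Denote also by $d_A$ the differential of the complex $A\otimes\B^{\otimes n}$ of the coadjoint module. Let $\kappa:A\to A\otimes\B$ be the map sending $b$ to $1\otimes b$ and obeying the same Leibniz rule as $[-,z]$. It commutes with the differentials, as both $d_A\kappa(b)$ and $\kappa(d_Ab)$ equal $-\sum_{i,j}\langle b,[a_i,a_j]\rangle\, b_i\otimes b_j$.

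Read $[\omega,z_k]$ as $\kappa(\omega)$, with values in the $k$th factor $\B$. Then each $\gamma\in D_n(N)$ becomes an operation $A^{\otimes N}\to A\otimes\B^{\otimes n}$, which commutes with the differentials in the graded sense.

Let $\theta=\sum_ib_i\otimes a_i\in A^1\otimes\A$, and send $\gamma\otimes P$ to its value at $(\theta,\ldots,\theta)$. The oddness of the $x_s$ accounts for that of $\theta$. By (\ref{eq:LBA}), this is a linear isomorphism from $\Har_m(D_n)$ to $C(n,m)$, preserving degrees and weights. The differential of $C(n,m)$ is $d_A+[\theta,-]$, and $d_A\theta=-\frac12[\theta,\theta]$. So $[\theta,-]$ and $d_A$ give the two terms in the parenthesis of (\ref{eq:har}).
\end{proof}

\subsection{A resolution of $D_n$}

Define $\Gr_n(I)$ like $G(n,m)$, but replace the outputs by \emph{white} vertices, labelled by $I$ and of arbitrary valence. Each component must contain a white vertex. The degree is $2v-e$ and the weight is $e-v-n$. Since $3v\leq2e$, each weight component is finite-dimensional.

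The differential splits black vertices as before. It also splits white vertices: a set of at least two half-edges at a white vertex is moved to a new black vertex, which is joined to the white one by a new first edge.

Then $\Gr_n$ is a module. Multiplication by $y_0$ adds an isolated white vertex. The substitution $y_s\to y_0y_s$ sums over the ways of distributing the half-edges at $s$ between $0$ and $s$.

We recall from \cite{Kon,LV} that $\Ger(J)$ embeds in the span of the graphs with vertex set $J$. The product is sent to the disjoint union, and the bracket to the sum of the ways of joining two graphs by an edge. This is a map of operads, and its image consists of cocycles for the splitting of white vertices. If $J=I\sqcup Z$, the $z_k$ are univalent in the image of $D_n(I)$. Viewing them as inputs, we get an injective map of modules $D_n\to\Gr_n$.

\begin{lemma}\label{lem:res}
The map $D_n(I)\to\Gr_n(I)$ is a quasi-isomorphism.
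\end{lemma}

\begin{proof}
We adapt the induction used in \cite{LV} for $n=0$. The differential creates a black vertex, so the map is injective in cohomology. The numbers $u(N,n)=\dim D_n(N)$ have the exponential generating series $(1-t)^{-1}(-\log(1-t))^n$, whence
$$u(N,n)=N\,u(N-1,n)+n\,u(N-1,n-1).$$
It suffices to show that the numbers $\dim H(\Gr_n(N))$ satisfy the corresponding inequality $\leq$. Indeed, for $N=0$ both families equal $1$ if $n=0$, and $0$ otherwise.

Fix a white vertex $w$. Let $R_1$ be spanned by the graphs in which $w$ is univalent and adjacent to a black vertex, and $R_2$ by those in which $w$ has valence $\geq2$. Both $R_1$ and $R_1\oplus R_2$ are subcomplexes. The component $R_2\to R_1$ of the differential moves all the half-edges at $w$ to a new black vertex, and is bijective. So $R_1\oplus R_2$ is acyclic.

In the quotient complex, $w$ is isolated, or is univalent and joined to one of the $N-1$ other white vertices or to one of the $n$ inputs. Delete $w$ and its edge, and also the input in the last case. This identifies the quotient, up to shifts, with the direct sum of $N$ copies of $\Gr_n(N-1)$ and $n$ copies of $\Gr_{n-1}(N-1)$.
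\end{proof}

\subsection{Proof of Theorem \ref{thm:graphs}}

In a given weight and degree, only finitely many $N$ contribute to $\Har_m(\Gr_n)$. So Lemmas \ref{lem:C} and \ref{lem:res} give a quasi-isomorphism $C(n,m)\to\Har_m(\Gr_n)$. Viewing outputs as white vertices, define
\begin{equation}\label{eq:incl}
G(n,m)\to\Har_m(\Gr_n),\qquad\Gamma\mapsto\Gamma\otimes(x_1\otimes\cdots\otimes x_m).
\end{equation}
The parenthesis in (\ref{eq:har}) vanishes on the image, so this is a map of complexes. Let us show that it is a quasi-isomorphism. Filter both sides by the number of black vertices. The filtration is finite in each weight, so we may discard the graph differential.

Cutting a graph at its white vertices leaves a \emph{core}, with a set $H$ of unlabelled loose ends. The graph is recovered from its core and a map $H\to I$. The condition on components says that each component of the core has a loose end. Let $M_H(I)$ be the span of the maps $H\to I$. Then the module $\Gr_n$ is the direct sum, over all cores, of the coinvariants of $M_H$ under the automorphism group of the core. The action is twisted by the sign of the permutation of the edges.

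Let $V$ be the space with basis $H$. Given a map $H\to\{1,\ldots,N\}$, substitute for $x_s$ the product in $S(V)$ of the elements of the fibre over $s$. This identifies $\Har_m(M_H)$ with the part, multilinear in $H$, of the $m$th tensor power of the free graded Lie algebra on $S(V)[-1]$. Formula (\ref{eq:har}) becomes the differential of Lemma \ref{lem:coH}. Therefore the cohomology is the multilinear part of $V^{\otimes m}$. It vanishes unless $|H|=m$, and then it has a basis indexed by the bijections $H\to\{1,\ldots,m\}$. After taking coinvariants and summing over cores, we obtain exactly the image of (\ref{eq:incl}).

All our maps preserve weights and are equivariant. The sign of $\SG_m$ comes from the oddness of $x_1,\ldots,x_m$. \qed

\subsection{Proof of Corollary \ref{cor:moduli}}

Consider a connected graph with first Betti number $g$ and with $v\geq1$. It has $k=g+v-1$ edges with two black ends. Its weight is $g+m-1$, and its degree is $p=k-2g-n+2$.

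For $2g+n+m\geq4$, the complex of these graphs, graded by $k$, computes $W_0H^k_c(\cM_{g,n+m})$; see \cite{CGP} and \cite[Theorem 1]{AWZ}. For $(g,n+m)=(0,3)$ there is a single graph, and the formula holds as well. The remaining connected graphs are an edge from an input to an output, an edge between two outputs, and a loop attached to an output. By their degrees and weights, they correspond to $\id$, $\delta$ and $\mu\delta$.

The disconnected part of $G(0,2)$ is $G(0,1)^{\otimes2}$. It has no cohomology in degrees $\leq1$, because $C^0(0,1)=0$. The connected part is $G(1,1)$, with degree and weight raised by one. So (\ref{eq:enr}) gives $H^1(0,2)=\KK\delta$. \qed

\begin{remark}
Theorem \ref{thm:inv} and Corollary \ref{cor:moduli} show that $W_0H_c^k(\cM_{g,r})=0$ for $g,r\geq1$ and $k<2g-2+r$. This is the weight zero case of Harer's bound \cite{Ha}. In the same way, the theorem of \cite{E2} on derivations is the weight zero case of the vanishing of $H_c^{2g-1}(\cM_{g,1})$ for $g\geq2$, proved in \cite{CFP}.
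\end{remark}

\section{Proofs of Theorem \ref{thm:chords} and Corollary \ref{cor:grt}}

\subsection{Description of $\cU_n$}

By definition \cite[\S1.3]{E3},
\begin{equation}\label{eq:U}
\cU_n^p=\bigoplus_N\big(\wedge^pL_y\otimes T_x^{\otimes n}\otimes T_y^{\otimes n}\big)_{[N]},
\end{equation}
and the $N$th summand has weight $N-p$. The antipode of $U(\D)$ commutes with the adjoint action and reverses products. So in order to compute the dimensions of the cohomology groups, we may place the $b$'s to the left of the $a$'s. We do so in this subsection and the next.

Let $W$ be a $\D$-module. The Schouten bracket and the action of $\B$ on $W$ extend to a bracket of $A$ with $A\otimes W$, which makes $A\otimes W$ a Gerstenhaber module.

\begin{lemma}\label{lem:DY}
The Chevalley--Eilenberg differential of the $\A$-module $W$ is a derivation of this bracket.
\end{lemma}

\begin{proof}
By the Leibniz rules, it suffices to consider $b\in\B$ and $w\in W$. The invariance of the scalar product of $\D$ gives
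\begin{align*}
d(bw)-[b,dw]&=\sum_i\big(b_i\otimes[a_i,b]w-[b,b_i]\otimes a_iw\big)\\
&=-\sum_{i,j}\langle b,[a_i,a_j]\rangle\, b_i\otimes b_jw=[db,w].\qedhere
\end{align*}
\end{proof}

Let $B_n(I)\subset\Ger(I\sqcup Z)$ be the span of the products of Lie words none of which contains two of the $z_k$. The Lie words containing $z_k$ have the basis $[y_{i_1},[\ldots,[y_{i_l},z_k]]]$. So $B_n(I)$ is the multilinear part of $S(L_y)\otimes T_y^{\otimes n}$, up to degree shifts, and
\begin{equation}\label{eq:dimB}
\dim B_n(I)=(n+1)(n+2)\cdots(n+|I|).
\end{equation}
By Lemma \ref{lem:DY}, each $\gamma\in B_n(N)$ defines an operation
$$A^{\otimes N}\otimes\bigotimes_k(A\otimes W_k)\to A\otimes\bigotimes_kW_k$$
which commutes with the differentials.

Take $W_k=U(\D)$, with the action by left multiplication. For $\mathbf N=(N_1,\ldots,N_n)$, let $I_{\mathbf N}=\{(k,j):1\leq k\leq n,\ 1\leq j\leq N_k\}$. In $\gamma\in B_n(I_{\mathbf N})$, substitute $b_{i(k,j)}$ for $y_{k,j}$ and $a_{i(k,1)}\cdots a_{i(k,N_k)}$ for $z_k$, and sum over the indices $i(k,j)$. The symmetric group permutes freely the multilinear monomials of $T_x^{\otimes n}$. So by (\ref{eq:U}) we get an isomorphism
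$$\bigoplus_{\mathbf N}B_n(I_{\mathbf N})\simeq\cU_n .$$
An element with $c$ brackets has weight $c$ and degree $p=|\mathbf N|-c$.

The differential of $\cU_n$ is the differential for left multiplication, minus right multiplication by $\theta$. We compute it as in Lemma \ref{lem:C}. The only change is that left multiplication by $\theta$ now enters through $dw=\sum b_i\otimes a_iw$, applied to the argument $z_k$. We obtain, up to the sign $(-1)^c$, the total differential of $n$ commuting families of cofaces. The $k$th family is
\begin{equation}\label{eq:cof}
\begin{gathered}
d^0:z_k\to z_ky_{k,1},\qquad d^j:y_{k,j}\to y_{k,j}y_{k,j+1}\quad(1\leq j\leq N_k),\\
d^{N_k+1}:\gamma\mapsto\gamma\,y_{k,N_k+1},
\end{gathered}
\end{equation}
with the usual renumbering of the variables $y_{k,\bullet}$.

\subsection{Proof of Theorem \ref{thm:chords}}

Formulas (\ref{eq:cof}) also define a larger complex
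$$E_n=\bigoplus_{\mathbf N}\Ger(I_{\mathbf N}\sqcup Z).$$
We grade it by $N=|\mathbf N|$. Its differential preserves the number $c$ of brackets.

\begin{lemma}\label{lem:acyc}
The cohomology of $E_n$ is one-dimensional, spanned by $z_1\cdots z_n$.
\end{lemma}

\begin{proof}
Adjoin $E_{n-1}$ to $E_n$ as the term $N_n=-1$, with coface $d^0$ equal to multiplication by $z_n$. Let $h$ be the operation which sets $z_n=1$ and then renames $y_{n,1},y_{n,2},\ldots$ as $z_n,y_{n,1},\ldots$. For the $n$th family, we have $hd^0=\id$ and $hd^j=d^{j-1}h$ for $j\geq1$. Moreover, $h$ commutes with the other families. So the augmented complex is contractible, and $E_{n-1}\to E_n$ is a quasi-isomorphism. Since $E_0=\KK$, the lemma follows.
\end{proof}

Let $\Ar(J)$ be the cohomology algebra of the space of configurations of points of $\mathbb C$ labelled by $J$. It is generated by classes $\omega_{ij}$ of degree one. We use three classical facts.

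1) $\Ar(J)$ is dual to $\Ger(J)$ \cite{Co}. In the embedding of $\Ger(J)$ into graphs, a monomial in the $\omega_{ij}$ reads off the coefficient of the graph with the corresponding edges.

2) $\Ar(I\sqcup Z)$ is a free $\Ar(Z)$-module, of rank $(n+1)\cdots(n+|I|)$ \cite{Arn}.

3) $\Ar(Z)$ is a Koszul algebra, with quadratic dual $U(\T_n)$ \cite{Koh,Bez}.

By 1), the transposes of the cofaces (\ref{eq:cof}) are algebra maps. They either identify two indices $i,i'$, sending $\omega_{ii'}$ to $0$, or send to $0$ all the generators involving a given $y$. In every case they fix the classes $\omega_{z_kz_l}$. By 2) and Lemma \ref{lem:acyc}, the graded dual $E_n^*$ is therefore a free resolution of the trivial $\Ar(Z)$-module $\KK$.

No graph occurring in $B_n(I)$ has an edge between two of the $z_k$. So $B_n(I)$ annihilates the ideal generated by the $\omega_{z_kz_l}$. By 2) and (\ref{eq:dimB}), it is the whole annihilator. Hence
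$$\cU_n\simeq\Hom_{\Ar(Z)}(E_n^*,\KK).$$
So the part of weight $c$ of $H^p(\cU_n)$ is the part of internal degree $c$ of $\Ext^{p+c}_{\Ar(Z)}(\KK,\KK)$. By 3), it vanishes for $p\neq0$, and for $p=0$ it has the dimension of the part of weight $c$ of $U(\T_n)$. Since $U(\T_n)$ injects into $H^0(\cU_n)$, the two spaces are equal. \qed

\subsection{Proof of Corollary \ref{cor:grt}}\label{sec:iota}

The coproduct and unit of $U(\D)$ make $n\mapsto\cU_n$ a module, and $n\mapsto U(\T_n)$ is a submodule. So $\Har_1(\cU)$ is a double complex, with differentials $d$ and $\pa$ (see (\ref{eq:cosimp})), placed in $p\geq0$, $n\geq1$. For $n=1$ it contains all cochains, for $n=2$ the symmetric ones, and for $n=3$ those satisfying the first two equations of (\ref{eq:grt}).

By Theorem \ref{thm:chords}, its $d$-cohomology is $\Har_1(U(\T))$, placed in $p=0$. To find its $\pa$-cohomology, apply Lemma \ref{lem:coH} to the coalgebra $T_x\otimes T_y=S(L_x\oplus L_y)$ in (\ref{eq:U}), as in \cite[Theorem 1.1]{E3}. We get
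$$\bigoplus_N\big(\wedge^pL_y\otimes(L_x\oplus L_y)\big)_{[N]},$$
placed in $n=1$. The summand $L_y$ contributes nothing, as it contains no $x$. What remains is $C^p(0,1)$. Therefore
$$H^2(0,1)\simeq H^3(\Har_1(U(\T))).$$

Symmetrization splits the module $U(\T)$ as $\bigoplus_lS^l(\T)$. The term $l=0$ has an acyclic Harrison complex, by Lemma \ref{lem:coH} with $V=0$. The cosimplicial vector space $\T$ has $\T_0=\T_1=0$. By the Eilenberg--Zilber and K\"unneth theorems, $\T^{\otimes l}$ has no cohomology in degrees $<2l$. So the terms $l\geq2$, which are direct summands of these, do not contribute to $H^3$. For $l=1$, the $3$-cocycles are the solutions of (\ref{eq:grt}). There are no nonzero $3$-coboundaries, because $\T_2=\KK t_{12}$ and $\pa t_{12}=0$. This proves the corollary.

We fix the sign of $\iota$ by the following description, which is that of the isomorphism given by a double complex. We have $\iota(\psi)=[\nu]$ whenever there exist a symmetric $j\in\cU_2^0$ and $v\in\cU_1^1$ such that
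\begin{equation}\label{eq:stair}
\pa j=\psi,\qquad dj=\pa v,\qquad dv=\nu\in C^2(0,1).
\end{equation}
The symmetry of $j$ may be dropped. Indeed, $\pa(j^{2,1})=-(\pa j)^{3,2,1}=\psi$ and $\pa v$ is symmetric, so $j$ can be replaced by $(j+j^{2,1})/2$. \qed

\section{Proof of Theorem \ref{thm:EK}}

\subsection{Comparison of two functors}

Let $Q,Q'$ be quantization functors which agree modulo $\hbar^k$, where $k\geq1$. Set $\dot m=m_k'-m_k$ and $\dot\Delta=\Delta_k'-\Delta_k$, and put $\nu(x,y)=\dot m(x,y)-\dot m(y,x)$ for $x,y\in\A$. Below, $g$ always denotes a map with universal components of weight $k$.

\begin{lemma}\label{lem:obs}
1) After conjugating $Q'$ by some $\id+\hbar^kg$, we may assume that $\dot\Delta|_\A=0$. Then $\nu$ is a cocycle in $C^2(0,1)$, of weight $k$. Its class $o(Q,Q')$ does not depend on $g$, and $o(Q,Q'')=o(Q,Q')+o(Q',Q'')$.

2) We have $o(Q,Q')=0$ if and only if a conjugate of $Q'$ by some $\id+\hbar^kg$ agrees with $Q$ modulo $\hbar^{k+1}$.
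\end{lemma}

\begin{proof}
The pair $(m_0+\epsilon\dot m,\Delta_0+\epsilon\dot\Delta)$ is a bialgebra structure on $U(\A)[\epsilon]$, where $\epsilon^2=0$. Call this bialgebra $H$. Coassociativity gives $\pa(\dot\Delta(x))=0$ for $x\in\A$. By Lemma \ref{lem:coH}, applied to $V=L_x$ in (\ref{eq:LBA}), we may write $\dot\Delta|_\A=\sigma+\pa g$ with $\sigma:\A\to\wedge^2\A$ universal of weight $k$.

Applying the coproduct of $H$ to the commutator of two elements of $\A$, we get
\begin{equation}\label{eq:comp}
d(\dot\Delta|_\A)=-\pa\nu .
\end{equation}
The right side takes values in symmetric tensors, so $d\sigma=0$. By Corollary \ref{cor:moduli}, and since $C^0(0,2)=0$, $\sigma$ is a multiple of $\delta$. For $k\geq2$ it vanishes because of its weight. For $k=1$ it vanishes by condition 1) in the definition of quantization functors.

Conjugation by $\id+\hbar^kg$ adds $\pa g$ to $\dot\Delta|_\A$ and $-dg$ to $\nu$. So we can achieve $\dot\Delta|_\A=0$. Then (\ref{eq:comp}) shows that $\nu$ takes values in $\A$, and the Jacobi identity in $H$ gives $d\nu=0$. The remaining conjugations are those with $g(\A)\subset\A$, and they change $\nu$ by an arbitrary coboundary of weight $k$. Additivity is clear. This proves 1) and the `if' part of 2).

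If $o(Q,Q')=0$, we may assume that $\nu=0$. Then the inclusion of $\A$ in $H$ is a Lie algebra map with primitive image. It extends to a bialgebra isomorphism $\id+\epsilon g:U(\A)[\epsilon]\to H$. This isomorphism is given by symmetrized products in $H$, so $g$ is universal of weight $k$. Conjugation by $\id-\hbar^kg$ kills $\dot m$ and $\dot\Delta$.
\end{proof}

\subsection{Variation of the associator}

We use the following properties of the Etingof--Kazhdan construction. See \cite[\S\S3--4]{EK1} and \cite{EK2}, and \cite[\S\S2, 6]{ATL1} for the formulation in terms of props. Together with $Q_\Phi$, it produces a twist $J\in1+\hbar\,\cU_2^0[[\hbar]]$ and a map $i:U(\A)[[\hbar]]\to U(\D)[[\hbar]]$. The map $i$ is given by universal normally ordered formulas, and reduces to the inclusion modulo $\hbar$. Moreover:

(a) $\Phi(\hbar t_{12},\hbar t_{23})\,J^{12,3}J^{1,2}=J^{1,23}J^{2,3}$;

(b) $i$ is a bialgebra map from $Q_\Phi$ to $U(\D)[[\hbar]]$, equipped with its usual product and the coproduct $J^{-1}\Delta_0(\cdot)J$;

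(c) modulo $\hbar^k$, the objects $Q_\Phi$, $J$ and $i$ depend only on the terms of weight $<k$ of $\Phi$.

\noindent Property (c) holds because these objects are composed of the associativity and commutativity constraints, their inverses, and maps which do not involve $\Phi$.

We also use Drinfeld's results \cite[\S5]{Dr2}. Associators over $\KK$ exist. If two of them, $\Phi$ and $\Phi'$, agree in weights $<k$, then their difference in weight $k$ belongs to $\grt$. For a given $\Phi$, every element of $\grt$ of weight $k$ arises in this way.

\begin{lemma}\label{lem:var}
If $\Phi$ and $\Phi'$ agree in weights $<k$ and $\Phi'-\Phi=\psi$ in weight $k$, then $o(Q_\Phi,Q_{\Phi'})=\iota(\psi)$.
\end{lemma}

\begin{proof}
Conjugate $Q_{\Phi'}$ as in Lemma \ref{lem:obs}, 1), and transport $i'$ accordingly. By (c), we have $J'=J+\hbar^kj$ and $i'|_\A=i|_\A+\hbar^kv$ modulo $\hbar^{k+1}$, with $j\in\cU_2^0$ and $v\in\cU_1^1$. Subtract the identities (a) and (b) for $\Phi$ from those for $\Phi'$, and take the coefficient of $\hbar^k$.

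From (a) we get $\pa j=\psi$. Since $\dot\Delta|_\A=0$, compatibility with the coproducts gives
$$\Delta_0v(x)+[\Delta_0x,j]=v(x)\otimes1+1\otimes v(x)\qquad(x\in\A),$$
that is, $dj=\pa v$. Compatibility with the products gives
$$[v(x),y]+[x,v(y)]=v([x,y])+\nu(x,y)\qquad(x,y\in\A),$$
that is, $dv=\nu$. These are the equations (\ref{eq:stair}).
\end{proof}

\subsection{End of proof of Theorem \ref{thm:EK}}

Let $Q$ be a quantization functor. It agrees with any $Q_\Phi$ modulo $\hbar$. Suppose that it agrees with $Q_\Phi$ modulo $\hbar^k$. By Corollary \ref{cor:grt}, $o(Q_\Phi,Q)=\iota(\psi)$ for some $\psi\in\grt$ of weight $k$. Choose an associator $\Phi'$ which agrees with $\Phi$ in weights $<k$ and differs from it by $\psi$ in weight $k$. Lemma \ref{lem:var} gives $o(Q_{\Phi'},Q)=0$. So a conjugate of $Q$ by some $\id+\hbar^kg$ agrees with $Q_{\Phi'}$ modulo $\hbar^{k+1}$. The successive associators and conjugations converge, and by (c), $Q$ is equivalent to the functor attached to the limit associator.

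Now suppose that $G=\id+\sum\hbar^lg_l$ conjugates $Q_\Phi$ to $Q_{\Phi'}$, and that $\Phi$ and $\Phi'$ first differ in weight $k$, by $\psi\neq0$. Let $g_l$ be the first nonzero term of $G-\id$, and assume that $l<k$. The two functors agree modulo $\hbar^{l+1}$, so $g_l$ is a derivation and a coderivation of $U(\A)$. It is therefore determined by its restriction to $\A$, which is a universal derivation of weight $l$. By (\ref{eq:enr}), we have $l=1$ and $g_1|_\A\in\KK\mu\delta$.

As in \cite{E2}, we remove this term by means of the antipode $S$ of $Q_\Phi$. We have $S^2(x)=x-\frac\hbar2\mu\delta(x)+O(\hbar^2)$ for $x\in\A$, and the maps $\exp(s\log S^2)$, $s\in\KK$, are universal automorphisms of $Q_\Phi$. Composing $G$ with one of them, we obtain $g_1=0$.

The argument just given then forces $G\equiv\id$ modulo $\hbar^k$. By Lemmas \ref{lem:obs} and \ref{lem:var}, $\iota(\psi)=o(Q_\Phi,Q_{\Phi'})=0$. This contradicts Corollary \ref{cor:grt}, and Theorem \ref{thm:EK} is proved. \qed

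\end{document}
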